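\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Haus}{\mathcal H}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\rin}{\rho_{\rm in}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title{The Bernoulli property and exact mixing rates for DiPerna--Lions flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop Pesin theory for the flows of time-periodic, incompressible velocity fields of class $W^{1+\theta,1}$. The region where the Lyapunov exponents do not vanish splits into countably many Bernoulli components. In any dimension, exponential mixing forces the whole flow to be Bernoulli. In two dimensions we determine the exact exponential rate at which a passive scalar is mixed. These results follow from a single Markov approximation, which is proved by comparing volumes and uses no invariant foliation.
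\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work asks how much randomness a rough incompressible flow must contain when it stretches, or mixes, at an exponential rate. We consider velocity fields on $\T^d$, $d\ge2$, such that
\begin{equation}\label{eq:class}
b\in L^1_{\rm loc}(\R_+;W^{1+\theta,1}(\T^d;\R^d))\ \text{ for some }\theta\in(0,1),\qquad \operatorname{div}b=0,\qquad b(t+1,\cdot)=b(t,\cdot).
\end{equation}
Such fields belong to $L^1_tW^{1,p}_x$ for some $p>1$, and the class allows any gradient in $L^1_t\mathrm{BV}_x$. By \cite{DPL89,A04}, $b$ has a unique regular Lagrangian flow $X_t$. It preserves Lebesgue measure, and $\rho(t)=\rin\circ X_t^{-1}$ is the bounded solution of
\begin{equation}\tag{TE}
\partial_t\rho+b\cdot\nabla\rho=0,\qquad \rho(0)=\rin .
\end{equation}
The dynamical system of interest is the map $X_1$, which need not be smooth on any open set.

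\subsection{The Ergodic Theory of Rough Flows}
Bru\`e, Colombo and Johansson \cite{BCJ25} defined Lyapunov exponents $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ for $X_1$, which we repeat according to multiplicity. They proved Ruelle's inequality and bounded the asymptotic rate of mixing in terms of the top exponent. In \cite{BCJ26} they obtained Pesin's entropy formula in the class \eqref{eq:class}. They observe there that Pesin theory, the classical route from exponents to ergodicity and mixing, is unknown for these flows. Thus the exponents were known to limit mixing, but not to produce it. We prove that:
\begin{enumerate}
\item nonzero exponents give \emph{Bernoulli components} of positive measure;
\item \emph{exponential mixing implies the Bernoulli property}, even if some exponents vanish;
\item in two dimensions, the exponent is \emph{exactly} the rate at which a scalar reaches small scales;
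\item weak \emph{unstable manifolds} exist and carry absolutely continuous conditional measures.
\end{enumerate}

\subsection{Bernoulli Components}
A system is \emph{Bernoulli} if it is measurably isomorphic to the shift on a sequence of independent, identically distributed random variables.

\begin{theorem}[Bernoulli Components]\label{thm:cells}
Let $b$ satisfy \eqref{eq:class}, and let $H$ be the set where no Lyapunov exponent vanishes. Up to a null set, $H$ is the union of at most countably many disjoint sets of positive measure, which are permuted by $X_1$. Each of these sets $C$ has a finite period $N$, and the restriction of $X_N$ to $C$ is Bernoulli.
\end{theorem}

We call these sets the \emph{Bernoulli cells}. For $d=2$ we have $H=\{\lambda_1>0\}$, and by Ruelle's inequality the complement carries no entropy. In particular, if $d=2$ and $X_1$ is weakly mixing with positive entropy, then it is Bernoulli.

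\subsection{Exponential Mixing}
Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH24} proved that exponentially mixing $C^{1+\alpha}$ diffeomorphisms preserving a smooth measure are Bernoulli. The same is true for our flows, and no decay rate for the error is needed. Let $\D(s)$ be the partition of $\T^d$ into dyadic cubes with side in $(e^{-s}/2,e^{-s}]$.

\begin{theorem}[Exponential Mixing Implies Bernoulli]\label{thm:EM}
Let $b$ satisfy \eqref{eq:class}. Suppose that for some $\gamma>0$
\begin{equation}\label{eq:EM}
\lim_{n\to\infty}\sum_{Q,Q'\in\D(\gamma n)}\big|\,|Q\cap X_n^{-1}(Q')|-|Q||Q'|\,\big|=0 .
\end{equation}
Then $X_1$ is Bernoulli. Condition \eqref{eq:EM} holds if there are $C,a>0$ and an integer $K\ge1$ such that
\begin{equation}\label{eq:decay}
\|\rho(n)\|_{\dot H^{-1}}\le Ce^{-an}\|\rin\|_{C^K}\quad\text{for all $n\ge1$ and all smooth mean-free }\rin .
\end{equation}
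\end{theorem}

Together with the entropy formula of \cite{BCJ26} and Ornstein's isomorphism theorem, this classifies the exponential mixers in the class \eqref{eq:class}: two of them are isomorphic if and only if their positive exponents have the same sum.

\subsection{Lyapunov Exponents and the Mixing Scale}
Consider the log-Sobolev norm
\[
\|f\|_{\dot H_{\log}}^2=\int_{\T^d}\int_{B_{1/5}(0)}\frac{|f(x+h)-f(x)|^2}{|h|^d}\,dh\,dx .
\]
It is shown in \cite{BCJ25} that $\limsup_{t}t^{-1}\|\rho(t)\|^2_{\dot H_{\log}}$ is at most $C(d)\|\rin\|_{L^\infty}^2$ times the integral of the top exponent of $X_1^{-1}$. For $d=2$ we replace this bound by an identity.

\begin{theorem}[Exact Mixing Rate]\label{thm:rate}
Let $d=2$, let $b$ satisfy \eqref{eq:class}, and write $\lambda=\lambda_1$. Let $\rin\in L^\infty$, and let $\bar\rho$ equal, on each Bernoulli cell, the average of $\rin$ over that cell. For every $\sigma>0$ such that $|\{\lambda=\sigma\}|=0$,
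\begin{equation}\label{eq:spectrum}
\lim_{n\to\infty}\sum_{|\xi|>e^{\sigma n}}|\hat\rho(n,\xi)|^2=\int_{\{\lambda>\sigma\}}|\rin-\bar\rho|^2\,dx .
\end{equation}
If moreover $\rin\in\mathrm{BV}$, then
\begin{equation}\label{eq:Hlog}
\lim_{n\to\infty}\frac1n\|\rho(n)\|_{\dot H_{\log}}^2=4\pi\int_{\{\lambda>0\}}\lambda\,|\rin-\bar\rho|^2\,dx .
\end{equation}
\end{theorem}

So the fluctuations of the scalar in a cell with exponent $\lambda$ are carried to wavenumbers $e^{\lambda n+o(n)}$. Conversely, suppose that a single bounded mean-free datum satisfies $\|\rho(n)\|_{\dot H^{-1}}\le Ce^{-an}$. For $\sigma<a$ the left side of \eqref{eq:spectrum} is then $\|\rin\|_{L^2}^2$. Hence $\{\rin\neq0\}$ is covered by Bernoulli cells with $\lambda\ge a$. We are not aware of Theorem~\ref{thm:rate} in the literature even for smooth fields.

\subsection{Unstable Plaques}
The possibility of weak stable and unstable manifolds is raised in \cite[Section 1.1]{BCJ26}. The next theorem provides unstable ones, and reversing time gives stable ones.

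\begin{theorem}[Unstable Plaques]\label{thm:plaques}
Let $b$ satisfy \eqref{eq:class} and let $1\le k<d$. Up to a null set, the set where exactly $k$ exponents are positive has a measurable partition with the following properties.
\begin{enumerate}
\item Each element lies in a $k$-dimensional Lipschitz graph.
\item If $x,y$ belong to the same element, then $\dd(X_n^{-1}(x),X_n^{-1}(y))$ decays exponentially.
\item The conditional measures of Lebesgue measure are absolutely continuous with respect to $\Haus^k$.
\end{enumerate}
\end{theorem}

\subsection{Connections to Previous Literature}
\begin{itemize}
\item \emph{Smooth and piecewise smooth maps.} For diffeomorphisms, Theorems~\ref{thm:cells} and~\ref{thm:plaques} are due to Pesin \cite{P77}, and the Bernoulli part builds on Ornstein and Weiss \cite{OW73}. Maps that are smooth away from a thin singular set are treated in \cite{KS86,CH96}. These works, and \cite{DKRH24}, use invariant or approximately invariant foliations and their absolute continuity.

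\item \emph{Ideas we borrow.} Upper bounds on the volume of dynamical balls are the basis of Ma\~n\'e's method \cite{M81}, which \cite{BCJ26} follows. There they are needed up to subexponential factors. We obtain them up to a factor $1+o(1)$ and compare them with a normalized Markov weight. Deducing near equality from a one-sided bound and the total mass resembles the use of Jensen's inequality in \cite{LY85}. Markov approximations for billiards appear in \cite{BSC91}, and Lemma~\ref{lem:transversal} is the basic estimate behind the avalanche principle \cite{GS01}. The idea of playing exponential mixing against subex\-po\-nen\-tial growth in the central directions is from \cite{DKRH24}.

\item \emph{What is not covered.} We need $\theta>0$ and make no claim for general $W^{1,p}$ fields. Already for $C^1$ maps, stable manifolds and absolute continuity can fail \cite{Pu84,RY80}. We also do not address the optimal cost in Bressan's problem \cite{B03}, whose conjectured exponential bound was disproved in \cite{BC26}.
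\end{itemize}

\subsection{Notation}
We write $|E|$ for Lebesgue measure and $\dd$ for the distance on $\T^d$. For nearby points, $y-x\in\R^d$ is the shortest displacement, and small subsets of $\T^d$ are identified with subsets of $\R^d$. Cubes are half-open. Matrices carry the operator norm, and $\chi_1\ge\dots\ge\chi_d$ are their singular values. Constants $C$ may change from line to line, and in expressions of the form $C\delta$ they are absolute.

\section{Framework}

\subsection{Singular Maps}
Only the following properties of $X_1$ will be used.

\begin{assumption}\label{ass}
The map $T\colon\T^d\to\T^d$ is invertible and preserves Lebesgue measure. There are $\theta\in(0,1]$, an integrable function $g\colon\T^d\to[0,\infty]$ and a Borel matrix field $A$ with $|\det A|=1$ such that, for all $x,y$,
\begin{gather}
|A(x)^{\pm1}|\le e^{g(x)},\qquad \dd(Tx,Ty)\le e^{g(x)+g(y)}\dd(x,y),\label{eq:lip}\\
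|A(x)-A(y)|\le e^{g(x)+g(y)}\dd(x,y)^\theta,\label{eq:holder}\\
\dd\big(Ty,\,Tx+A(x)(y-x)\big)\le e^{g(x)+g(y)}\dd(x,y)^{1+\theta}\quad\text{if }\dd(x,y)<1/2.\label{eq:taylor}
\end{gather}
\end{assumption}

This is essentially \cite[Assumption 1.2]{BCJ26}, with $g$ only integrable. Volume-preserving $C^{1+\theta}$ diffeomorphisms satisfy it with $g$ constant.

\subsection{Regular Lagrangian Flows}

\begin{lemma}\label{lem:flows}
If $b$ satisfies \eqref{eq:class}, then $X_1$ and $X_1^{-1}$ satisfy Assumption~\ref{ass}, with any smaller exponent in place of $\theta$ and with $A$ equal to the approximate differential.
\end{lemma}

\begin{proof}
For $X_1$, the Lipschitz bound and \eqref{eq:holder}--\eqref{eq:taylor} are the content of \cite[Theorem 2.3]{BCJ26}; we set $g=\infty$ on the exceptional null set. The approximate differential of $X_t$ solves $\dot W=\nabla b(t,X_t)W$ with $W_0=\mathrm{id}$, see \cite{BCJ25,BCJ26}. Therefore $\det A=1$ and $|A(x)^{\pm1}|\le\exp\int_0^1|\nabla b|(t,X_t(x))\,dt$. We add this integral to $g$. Finally, $X_1^{-1}$ is the time-one map of $-b(1-t,\cdot)$.
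\end{proof}

From now on $T$ is any map satisfying Assumption~\ref{ass}. We prove Theorems~\ref{thm:cells}, \ref{thm:EM} and~\ref{thm:plaques} with $T$ in place of $X_1$. Theorem~\ref{thm:rate} also uses the assumption for $T^{-1}$.

\section{Elements of Ergodic Theory}

\subsection{Lyapunov Regularity}
Let $A^n(x)=A(T^{n-1}x)\cdots A(x)$, and let $\bar g$ be the Birkhoff average of $g$. The exponents $\lambda_i$ of this cocycle satisfy $|\lambda_i|\le\bar g$ and $\sum_i\lambda_i=0$.

\begin{lemma}\label{lem:regular}
For a.e.\ $x$ and every $i$, as $|t|+n\to\infty$ with $t\in\Z$ and $n\ge0$,
\[
\log\chi_i\big(A^n(T^tx)\big)=n\lambda_i(x)+o(|t|+n),\qquad \sum_{u=t}^{t+n-1}g(T^ux)=n\bar g(x)+o(|t|+n).
\]
\end{lemma}

\begin{proof}
The second formula is Birkhoff's theorem for $T$ and $T^{-1}$. The two-sided Oseledets theorem \cite{V14} gives a basis $(e_i)$ with $\log|A^t(x)e_i|=t\lambda_i+o(|t|)$ as $t\to\pm\infty$. The matrix $W_t$ with columns $e^{-t\lambda_i}A^t(x)e_i$ has norm $e^{o(|t|)}$, and $|\det W_t|$ is constant. Hence $|W_t^{-1}|\le e^{o(|t|)}$ as well. The first formula follows from $A^n(T^tx)=W_{t+n}\operatorname{diag}(e^{n\lambda_i})W_t^{-1}$.
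\end{proof}

We call a Borel set \emph{uniform} if $\bar g$ is bounded on it and the error terms above are uniform on it. By Egorov's theorem, every set has uniform subsets of almost full measure.

\begin{lemma}\label{lem:slow}
Let $\sigma,\delta>0$ and $W=\{\lambda_1<\sigma\}$. There is $G\subseteq W$ with $|W\setminus G|<\delta$ such that
\[
\sup\{\dd(T^nx,T^ny):x,y\in G\text{ lie in the same cube of }\D(\sigma n)\}\to0 .
\]
\end{lemma}

\begin{proof}
Choose $\eps>0$ and a uniform set $G$ on which $\lambda_1\le\sigma':=\sigma-2\eps$. Let $w_t=T^ty-T^tx$. For large $n$ we show by induction on $t\le n$ that $|w_t|\le e^{\sigma't+\eps n}|w_0|$, which implies $|w_t|\le\sqrt d\,e^{-\eps n}$. If the bound holds for $u<t$, then \eqref{eq:taylor} gives $|w_{u+1}-A(T^ux)w_u|\le e^{o(n)-\theta\eps n}|w_u|$. Propagating these errors with the cocycle, we find
\[
|w_t|\le e^{\sigma't+o(n)}\big(1+ne^{\eps n-\theta\eps n}\big)|w_0|\le e^{\sigma't+\eps n}|w_0|.\qedhere
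\]
\end{proof}

\subsection{Dependence and the Bernoulli Property}
For random variables $X,Y$ with finitely many values, let
\[
\beta(X,Y)=\tfrac12\sum_{x,y}\big|\mathbb P(X=x,Y=y)-\mathbb P(X=x)\mathbb P(Y=y)\big|
\]
be the total variation distance between their joint law and the product of their laws. We use two elementary facts.
\begin{itemize}
\item Changing the joint law by $\delta$ in total variation changes $\beta$ by at most $3\delta$.
\item $\beta$ does not increase when a function, or a Markov kernel, is applied to either variable.
\end{itemize}

We regard a finite partition $P$ as a random variable, and write $P_I=(P\circ T^t)_{t\in I}$. A partition is \emph{dyadic} if it is one of the $\D(s)$. The \emph{tail} of $P$ is the $\sigma$-algebra $\bigcap_t\sigma(P_{(-\infty,-t]})$. By the theorem of Rokhlin and Sinai \cite{RS61}, it coincides with $\bigcap_t\sigma(P_{[t,\infty)})$ up to null sets.

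\begin{theorem}[Ornstein \cite{O74}]\label{thm:Ornstein}
Consider an invertible ergodic system on $\T^d$. Suppose that for every dyadic $P$ and every $\delta>0$ there are integers $n\ge1$ and $0\le n'\le\delta n$ such that
\[
\beta\big(P_{[-m,0)},P_{[n',n)}\big)\le\delta\quad\text{for all }m\ge1 .
\]
Then the system is Bernoulli.
\end{theorem}

Indeed, the expected $\bar d$-distance between the law of $P_{[0,n)}$ and its conditional law given $P_{[-m,0)}$ is at most $2\delta$. So every dyadic partition is very weak Bernoulli. Such partitions generate Bernoulli factors, and an increasing limit of Bernoulli factors is Bernoulli \cite{O74}.

\section{The Bernoulli Property}

\subsection{Markov Approximation}\label{sec:setting}
Let $\Lambda$ be a set of positive measure with $T^N\Lambda=\Lambda$ for some $N\ge1$, and let $\mu$ be normalized Lebesgue measure on $\Lambda$. Fix $1\le k<d$, $L\ge1$ and $\kappa\in(0,1)$. Assume that on $\Lambda$
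\[
\bar g\le L,\qquad\lambda_k\ge2\kappa,
\]
and that we are in one of the following cases. In each case a function $s(t)$ is defined in terms of a large parameter $s_0$.
\begin{itemize}
\item[(H)] $\lambda_{k+1}\le-2\kappa$ on $\Lambda$, and $s(t)=s_0+\kappa|t|$ for $t\in\Z$.
\item[(C)] $\lambda_{k+1}\le0$ on $\Lambda$, and $s(t)=s_0-\kappa t$ for $t\le s_0/(2\kappa)$.
\end{itemize}
The orbit will be observed with precision $e^{-s(t)}$. In case (C) the precision decreases with time, which hides the growth in the central directions.

Put $c=\theta/(100L)$ and $t_0=0$, and define
\[
t_{j+1}=t_j+\lceil cs(t_j)\rceil\quad(j\ge0),\qquad t_{j-1}=t_j-\lceil cs(t_j)\rceil\quad(j\le0).
\]
In case (C) we keep only the indices with $t_j\le s_0/(2\kappa)$. Let $s_j=s(t_j)$ and $n_j=t_{j+1}-t_j$, and let $r_j$ be the side of the cubes of $\D(s_j)$. For large $s_0$,
\begin{equation}\label{eq:grid}
\frac{cs_j}2\le n_j\le2cs_j,\qquad |s_{j+1}-s_j|=\kappa n_j\le\frac{s_j}{50},\qquad |t_j|\le\frac{s_j}\kappa,\qquad\sum_j\frac1{s_j}\le\frac{C(c,\kappa)}{s_0}.
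\end{equation}
The last bound holds because $s_j$ grows geometrically as $|j|\to\infty$, and in case (C) the number of positive indices is bounded. Finally, let $Q_j(x)$ be the cube of $\D(s_j)$ containing $T^{t_j}x$, and let $S_j=(Q_{j-1},Q_j)$.

\begin{proposition}\label{prop:key}
For every $\delta>0$ and all sufficiently large $s_0$ there is a set $G\subseteq\Lambda$ with $\mu(G)\ge1-\delta$ such that the following holds.
\begin{enumerate}
\item For all $\ell<m$, the law of $(S_{\ell+1},\dots,S_m)$ under $\mu$ is within $\delta$, in total variation, of the law of a Markov chain.
\item For $x\in G$ we have $\dist(T^{t_j}x,\partial Q_j(x))\ge r_j/s_j$ for every $j$. If $x,y\in G$ and $Q_j(x)=Q_j(y)$, then
\[
\dd(T^tx,T^ty)\le e^{s_j/10}\,\dd(T^{t_j}x,T^{t_j}y)\quad\text{for }t_j\le t\le t_{j+1}.
\]
\item In case (H), suppose that $\lambda_{k+1}\le-\lambda\le-2\kappa$ on $\Lambda$. For every large $n$ there is $m$ such that $\dd(T^nx,T^ny)\le e^{-(\lambda-\kappa)n}$ whenever $x,y\in G$ and $Q_j(x)=Q_j(y)$ for $0\le j\le m$.
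\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sec:key}. We first record two consequences.

Say that a random variable is \emph{read from} a family of the $Q_j$ if it agrees with a function of finitely many of them outside a set of $\mu$-measure $C\delta$. Suppose that $X$ is read from $(Q_j)_{j\le0}$ and that $Y$ is read from $(Q_j)_{j\ge i}$, where $i\ge0$. Then
\begin{equation}\label{eq:screen}
\beta(X,Y)\le\beta(X,S_0)+C\delta,\qquad \beta(X,Y)\le\beta(S_0,S_i)+C\delta .
\end{equation}
For exact functions of an exact Markov chain, these inequalities hold with no error by the monotonicity of $\beta$. The general case follows from (i).

Next, let $P$ be dyadic and $t_j\le t<t_{j+1}$. By (ii), two points of $G$ with the same $Q_j$ are within $e^{-s(t)/2}$ of each other at time $t$. So $P(T^tx)$ is a function of $Q_j(x)$ for all $x\in G$ with $\dist(T^tx,\partial P)>e^{-s(t)/2}$. The excluded points have $\mu$-measure at most $C(P,\Lambda)e^{-s(t)/2}$. Hence, for a finite set of times $I$,
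\begin{equation}\label{eq:read}
P_I\text{ is read from }\{Q_j:I\cap[t_j,t_{j+1})\ne\emptyset\}\quad\text{provided}\quad C(P,\Lambda)\sum_{t\in I}e^{-s(t)/2}\le\delta .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:cells}}
Let $\mathcal T$ be the $\sigma$-algebra generated by the increasing family of the tails of all dyadic partitions. It is invariant under $T^{\pm1}$. By Birkhoff's theorem it contains all invariant sets, up to null sets.

In case (H), fix $\delta$ and $s_0$. By \eqref{eq:screen} and \eqref{eq:read}, for every dyadic $P$ there is $t^*$ such that
\begin{equation}\label{eq:screenP}
\beta(X,Y)\le\beta(X,S_0)+C\delta
\end{equation}
whenever $X$ is a function of $P_{[-m,-t^*]}$ and $Y$ is a function of $P_{[t^*,m]}$ for some $m$. The finite partition $S_0$ does not depend on $P$.

\medskip\noindent
\textbf{Claim:} the restriction of $\mathcal T$ to $H$ is purely atomic.

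Otherwise its nonatomic part is an invariant set of positive measure. It contains an invariant set $\Lambda$ that falls under case (H) for some $k,L,\kappa$. Since $(\mathcal T,\mu)$ is nonatomic, there are independent sets $E_i\in\mathcal T$ with $\mu(E_i)=1/2$. By Bessel's inequality, $\beta(1_{E_i},S_0)\to0$.

By approximation we find a set $E$ in the tail of some dyadic $P$ with $|\mu(E)-\frac12|\le\delta$ and $\beta(1_E,S_0)\le\delta$. This set belongs to both the past and the future tail. So $1_E$ is approximated arbitrarily well both by variables $X$ and by variables $Y$ as in \eqref{eq:screenP}. It follows that
\[
2\mu(E)(1-\mu(E))=\beta(1_E,1_E)\le C\delta,
\]
which is false for small $\delta$. This proves the claim.

\medskip
The map $T$ permutes the atoms and preserves their measure. So each atom $\Lambda$ satisfies $T^N\Lambda=\Lambda$ for some $N$. The exponents and $\bar g$ are constant on $\Lambda$, so case (H) applies. The tail of every dyadic $P$ is trivial for $\mu$. By the reverse martingale theorem,
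\begin{equation}\label{eq:K}
\lim_{t\to\infty}\sup_m\beta(P_{[-m,-t]},S_0)=0 .
\end{equation}
Since $\delta$ is arbitrary, \eqref{eq:screenP} and \eqref{eq:K} give $\sup_m\beta(P_{[-m,-t]},P_{[t,m]})\to0$ as $t\to\infty$. Keeping only the times that are multiples of $N$, we see that $(T^N,\mu)$ is mixing and satisfies the hypothesis of Theorem~\ref{thm:Ornstein}. Hence it is Bernoulli. \qed

\subsection{Proof of Theorem~\ref{thm:EM}}
We first show that \eqref{eq:decay} implies \eqref{eq:EM}. For each cube $Q$ of side $r$, choose a smooth function $0\le\varphi_Q\le1_Q$ with $\int\varphi_Q\ge(1-Cr)|Q|$ and $\|\varphi_Q\|_{C^K}\le Cr^{-2K}$. Then
\[
|Q\cap T^{-n}Q'|\ge\int\varphi_Q\,\varphi_{Q'}\circ T^n\ge(1-Cr)|Q||Q'|-Ce^{-an}r^{-4K}.
\]
The sum in \eqref{eq:EM} is twice the sum of the positive parts of $|Q||Q'|-|Q\cap T^{-n}Q'|$. It is therefore at most $Cr+Ce^{-an}r^{-4K-2d}$, which tends to zero if $\gamma<a/(4K+2d)$.

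Now assume \eqref{eq:EM}, that is, $\beta(\D(\gamma n),\D(\gamma n)\circ T^n)\to0$. Then $T$ is mixing, so the exponents and $\bar g$ are constant. We have $\lambda_1>0$. Otherwise Lemma~\ref{lem:slow} would show that, for a fixed dyadic $P$, the variable $P\circ T^n$ agrees with a function of $\D(\gamma n)$ outside an arbitrarily small set, contradicting \eqref{eq:EM}. Let $k$ be the number of positive exponents, so that $1\le k<d$.

Fix a dyadic $P$ and $\delta\in(0,1)$. We apply Proposition~\ref{prop:key} in case (C), with $\Lambda=\T^d$, with $s_0$ large and with
\[
\kappa\le\min\Big\{\frac{\lambda_k}2,\ \frac{\delta}{4(4/\gamma+1)}\Big\}.
\]
Let $j^*$ be the last index, and let $i$ be the first index with $t_{i-1}\ge4s_0/\gamma$. Then
\[
t_i\le(4/\gamma+1)s_0\le\frac{\delta s_0}{4\kappa}\le\delta\,t_{j^*}.
\]

Let $j\in\{0,i\}$, and suppose that two points of $G$ lie in the same cube of $\D(4s_0)$ at time $t_{j-1}$. They share $Q_{j-1}$. By Proposition~\ref{prop:key}(ii), their distance at time $t_j$ is less than $r_j/s_j$, so they also share $Q_j$. Thus $S_j$ is, on $G$, a function of $\D(4s_0)\circ T^{t_{j-1}}$.

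The gap $n=t_{i-1}-t_{-1}$ satisfies $\gamma n\ge4s_0$. So \eqref{eq:EM} gives $\beta(S_0,S_i)\le C\delta$ for large $s_0$. Moreover, $\sum_te^{-s(t)/2}\to0$ as $s_0\to\infty$. From \eqref{eq:read} and \eqref{eq:screen} we conclude that
\[
\beta\big(P_{[-m,0)},P_{[t_i,t_{j^*})}\big)\le C\delta\quad\text{for every }m,
\]
and Theorem~\ref{thm:Ornstein} applies. \qed

\section{The Rate of Mixing}

In this section $d=2$ and $T=X_1$. The exponents of both $T$ and $T^{-1}$ are $\pm\lambda$. We first locate the energy of the scalar with averages over cubes, and then pass to Fourier modes.

For $f\in L^2$, write $f_n=f\circ T^{-n}$. Let $f^\sigma$ equal $f$ on $\{\lambda\le\sigma\}$, and equal the average of $f$ over each Bernoulli cell in $\{\lambda>\sigma\}$. Let $\E^\sigma_n$ be the conditional expectation with respect to $\D(\sigma n)$.

\begin{lemma}\label{lem:cubes}
If $\sigma>0$ and $|\{\lambda=\sigma\}|=0$, then $\|\E_n^\sigma f_n-(f^\sigma)_n\|_{L^2}\to0$ for every $f\in L^2$.
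\end{lemma}

\begin{proof}
Both terms are linear contractions of $f$, so it suffices to treat three kinds of functions.

First let $f=1_\Lambda$, where $\Lambda\subseteq\{\lambda>\sigma\}$ is a cell. The sequence $f_n$ takes finitely many values in $L^2$, so $\E_n^\sigma f_n-f_n\to0$.

Next let $f=\varphi1_W$, where $W=\{\lambda<\sigma\}$ and $\varphi$ is continuous. By Lemma~\ref{lem:slow} for $T^{-1}$, there are uniformly bounded $\D(\sigma n)$-measurable functions $\psi_n$ such that $\varphi_n-\psi_n\to0$ in measure on $W$. Since $W$ is invariant, $f_n-\psi_n\E_n^\sigma1_W\to0$ in $L^2$. So again $\E_n^\sigma f_n-f_n\to0$.

Finally let $f=\varphi1_\Lambda$, where $\Lambda$ is a cell with period $N$ and exponent $\lambda>\sigma$, the function $\varphi$ is measurable with respect to a dyadic $P$, and $\int_\Lambda\varphi=0$. Apply Proposition~\ref{prop:key} in case (H), with $\kappa<(\lambda-\sigma)/2$. By \eqref{eq:read} and \eqref{eq:K}, there is a multiple $t$ of $N$ such that $X=P\circ T^{-t}$ is read from $(Q_j)_{j\le0}$ and $\beta(X,S_0)\le\delta$.

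For large $n$, the variable $Y=\D(\sigma n)\circ T^{n-t}$ is read from $(Q_j)_{j\ge0}$. This follows from Proposition~\ref{prop:key}(iii), because the points within $e^{-(\lambda-\kappa)(n-t)}$ of the boundaries of the cubes of $\D(\sigma n)$ have vanishing measure. By \eqref{eq:screen} and the invariance of $\mu$ under $T^t$, we get $\beta(P,\D(\sigma n)\circ T^n)\le C\delta$. Hence
\[
\|\E_n^\sigma f_n\|_{L^1}=\sum_{Q\in\D(\sigma n)}\Big|\int_\Lambda\varphi\,1_Q\circ T^n\Big|\le C\delta\|\varphi\|_{L^\infty}.
\]
Since $\delta$ is arbitrary and $f$ is bounded, $\E_n^\sigma f_n\to0=(f^\sigma)_n$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $f=\rin$, and let $\mathbb F_n^\sigma$ be the projection onto the Fourier modes $|\xi|\le e^{\sigma n}$. For $0<\sigma'<\sigma<\sigma''$, the operators $(1-\mathbb F_n^\sigma)\E_n^{\sigma'}$ and $(1-\E_n^{\sigma''})\mathbb F_n^\sigma$ tend to zero in norm. For the first, note that translating a step function of mesh $r$ by $h$ changes it by a relative amount $O(\sqrt{|h|/r})$ in $L^2$. For the second, use Poincar\'e's inequality on each cube. Consequently
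\[
\|\E_n^{\sigma'}f_n\|_{L^2}-o(1)\le\|\mathbb F_n^\sigma f_n\|_{L^2}\le\|\E_n^{\sigma''}f_n\|_{L^2}+o(1).
\]
We apply Lemma~\ref{lem:cubes} and let $\sigma',\sigma''\to\sigma$. This gives $\|\mathbb F_n^\sigma f_n\|_{L^2}\to\|f^\sigma\|_{L^2}$, which is \eqref{eq:spectrum}.

For \eqref{eq:Hlog}, polar coordinates give
\[
\int_{B_{1/5}(0)}|e^{2\pi i\xi\cdot h}-1|^2\,|h|^{-2}\,dh=4\pi\log|\xi|+O(1),\qquad\xi\ne0 .
\]
If $F_n(\sigma)$ denotes the sum in \eqref{eq:spectrum}, it follows that
\[
\frac1n\|f_n\|^2_{\dot H_{\log}}=4\pi\int_0^\infty F_n(\sigma)\,d\sigma+O(1/n).
\]
By \eqref{eq:spectrum} and bounded convergence, it remains to show that $\int_R^\infty F_n$ is small for large $R$, uniformly in $n$.

Since $f\in\mathrm{BV}$, there is an integrable $g_0\ge0$ with $|f(x)-f(y)|\le e^{g_0(x)+g_0(y)}\dd(x,y)$. It is obtained from the logarithm of the maximal function of $|Df|$. Let $g'$ be the function in Assumption~\ref{ass} for $T^{-1}$, and set $G_n=g_0\circ T^{-n}+\sum_{u<n}g'\circ T^{-u}$. Then $|f_n(x)-f_n(y)|\le e^{G_n(x)+G_n(y)}\dd(x,y)$, and so
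\[
F_n(\sigma)\le C\sup_{|h|\le e^{-\sigma n}}\|f_n(\cdot+h)-f_n\|_{L^2}^2\le C\|f\|_{L^\infty}^2\,|\{G_n>\sigma n/4\}|+Ce^{-\sigma n}.
\]
The functions $G_n/n$ are uniformly integrable, which gives the required bound.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

Each time step is short enough that the dynamics is almost affine on the good points of a cube. It is also long enough that, at the scale of the next cube, the image is flattened onto a $k$-plane. For affine maps, the probability of the next cube would be proportional to the area of its intersection with this plane. These proportions define a Markov chain.

We prove only an \emph{upper} bound: the volume of the good points with a given itinerary is at most $1+o(1)$ times its Markov weight. This suffices, since both have total mass close to one. An upper bound is unaffected by the removal of bad points, and so we never need to know where the singularities of $T$ are.

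\subsection{Good Points}
Fix $\delta\in(0,1)$ and a uniform set $G_0\subseteq\Lambda$ with $\mu(G_0)\ge1-\delta/10$. Let $G$ consist of the points $x\in G_0$ such that
\begin{equation}\label{eq:margin}
\dist(T^{t_j}x,\partial Q_j(x))\ge r_j/s_j\quad\text{for every }j .
\end{equation}
We have $\mu(G_0\setminus G)\le2d|\Lambda|^{-1}\sum_js_j^{-1}$. By \eqref{eq:grid}, $\mu(G)\ge1-\delta/5$ for large $s_0$.

Also by \eqref{eq:grid}, the errors in Lemma~\ref{lem:regular} over the time interval $[t_{j-1},t_{j+1}]$ are $o(s_j)$. Here and below, $o(s_j)$ is bounded by a fixed sublinear function of $s_j$, independent of $s_0$, of $j$ and of the point of $G$.

A quantity attached to the index $j$ is called \emph{tame} if it is at most $e^{o(s_j)}$. It is called \emph{negligible} if it is at most $e^{-c's_j}$ for large $s_0$, with $c'>0$ depending only on $\theta,L,\kappa$. We denote negligible quantities by $\nu_j$, which may change from line to line. Consecutive $s_j$ are comparable, so these notions are the same for $j$ and $j\pm1$. A tame multiple of a negligible quantity is negligible. Finally, $\sum_j\nu_j\to0$ as $s_0\to\infty$.

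\subsection{Affine Approximation}
For every cube $Q\in\D(s_j)$ that meets $T^{t_j}G$, choose a point $x_Q\in Q\cap T^{t_j}G$ and put $A_Q=A^{n_j}(x_Q)$. Set
\[
E_j=e^{\theta s_j/40},\qquad\eps_j=e^{-\theta s_j/2},
\]
so that $\eps_jE_j^{10}$ is negligible.

\begin{lemma}\label{lem:affine}
Let $x,y\in Q\cap T^{t_j}G$. Then $\dd(T^ux,T^uy)\le E_j^2|x-y|$ for $0\le u\le n_j$, and
\[
|A^{n_j}(x)-A_Q|\le\eps_j,\qquad|T^{n_j}y-T^{n_j}x-A_Q(y-x)|\le\eps_j|y-x| .
\]
\end{lemma}

\begin{proof}
Write $n=n_j$ and $E=E_j$. Since $Ln\le\theta s_j/50$, we have $\exp\sum_{u<n}g(T^ux)\le E$, and likewise for $y$. Also $n\le E$. The first claim now follows from \eqref{eq:lip}. Moreover, every partial product of $A$ along either orbit has norm at most $E$, as does its inverse. Telescoping with \eqref{eq:holder} and \eqref{eq:taylor}, we get
\[
|A^n(x)-A^n(y)|\le E^7|x-y|^\theta,\qquad|T^ny-T^nx-A^n(x)(y-x)|\le E^8|x-y|^{1+\theta}.
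\]
We use the first inequality for the pair $x,x_Q$, and note that $2E^8(\sqrt d\,r_j)^\theta\le\eps_j$.
\end{proof}

Together with \eqref{eq:margin}, this proves Proposition~\ref{prop:key}(ii).

By Lemma~\ref{lem:regular}, $\chi_k(A_Q)\ge e^{2\kappa n_j-o(s_j)}$. In case (H) we have $\chi_{k+1}(A_Q)\le e^{-2\kappa n_j+o(s_j)}$, and $r_{j+1}/r_j=e^{\pm\kappa n_j}$ up to a factor $2$. In case (C) we have $\chi_{k+1}(A_Q)\le e^{o(s_j)}$, and $r_{j+1}/r_j=e^{\kappa n_j}$ up to a factor $2$. In both cases,
\begin{equation}\label{eq:gaps}
\frac{(\chi_{k+1}(A_Q)+\eps_j)\,r_j}{r_{j+1}},\qquad\frac{r_{j+1}}{\chi_k(A_Q)\,r_j},\qquad\frac{\chi_{k+1}(A_Q)+\eps_j}{\chi_k(A_Q)}\qquad\text{are negligible.}
\end{equation}

Let $V_Q$ be the span of the first $k$ right singular vectors of $A_Q$, and let $P_Q$ be the orthogonal projection onto $V_Q$. Define
\begin{gather*}
U_Q=A_QV_Q,\qquad J_Q=\chi_1(A_Q)\cdots\chi_k(A_Q),\\
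\Pi_Q=T^{n_j}x_Q+U_Q,\qquad\Psi_Q(y)=T^{n_j}x_Q+A_QP_Q(y-x_Q).
\end{gather*}
Thus $\Psi_Q$ is an affine map onto the $k$-plane $\Pi_Q$. Since $|A_Q(1-P_Q)|=\chi_{k+1}(A_Q)$, Lemma~\ref{lem:affine} and \eqref{eq:gaps} give
\begin{equation}\label{eq:flat}
|T^{n_j}z-\Psi_Q(z)|\le\nu_jr_{j+1}\quad\text{for all }z\in Q\cap T^{t_j}G .
\end{equation}

A string of consecutive cubes is \emph{admissible} if it is part of the itinerary $(Q_j(x))_j$ of some $x\in G$. Along an admissible string we write $A_j,V_j,U_j,P_j,J_j,\Pi_j,\Psi_j$ for the objects attached to $Q_j$. We also set
\[
v_j=\Haus^k(\Pi_{j-1}\cap Q_j),\qquad\alpha_j=\big|\det\big(P_j\colon U_{j-1}\to V_j\big)\big| .
\]
Both numbers depend only on the pair $(Q_{j-1},Q_j)$. By \eqref{eq:flat} and \eqref{eq:margin}, $v_j>0$. The singular values of an orthogonal projection are at most one, so $|P_ju|\ge\alpha_j|u|$ for $u\in U_{j-1}$.

\subsection{Transversality and Cones}

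\begin{lemma}\label{lem:transversal}
For every admissible pair $(Q_{j-1},Q_j)$, the number $1/\alpha_j$ is tame.
\end{lemma}

\begin{proof}
Take $x\in G$ with these two cubes. By Lemma~\ref{lem:affine}, the matrices $A_{j-1}$, $A_j$ and $A_jA_{j-1}$ have the same singular values as the corresponding products along the orbit of $x$, up to factors $1+\nu_j$. Indeed, the errors are negligible even after division by the smallest singular value. Applying Lemma~\ref{lem:regular} to these three products, we obtain
\[
\big|\textstyle\bigwedge^k(A_jA_{j-1})\big|\ge e^{-o(s_j)}J_jJ_{j-1}.
\]
Let $\mathbf u_i$ and $\mathbf v_i$ be suitably oriented unit $k$-vectors of $U_i$ and $V_i$. The operator $J_i^{-1}\bigwedge^kA_i$ differs from $\mathbf u_i\otimes\mathbf v_i$ by $\chi_{k+1}(A_i)/\chi_k(A_i)$ in norm, which is negligible. Since $|\langle\mathbf v_j,\mathbf u_{j-1}\rangle|=\alpha_j$, it follows that
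\[
\big|\textstyle\bigwedge^k(A_jA_{j-1})\big|\le(\alpha_j+\nu_j)J_jJ_{j-1}.
\]
Comparing the two bounds proves the lemma.
\end{proof}

For $x,y\in G$ put $w_j=T^{t_j}x-T^{t_j}y$. If $x$ and $y$ share $Q_{j-1}$ and $Q_j$, we call $w_j$ \emph{unstable} when $\dist(w_j,U_{j-1})\le\alpha_j|w_j|/4$.

\begin{lemma}\label{lem:cone}
Let $x,y\in G$ share $Q_j$.
\begin{enumerate}
\item If $w_j$ is unstable, or if $w_j\in V_j$, then
\[
|w_{j+1}-A_jP_jw_j|\le\nu_j|A_jP_jw_j|\quad\text{and}\quad|w_{j+1}|\ge|w_j| .
\]
In particular $w_{j+1}$ makes a negligible angle with $U_j$, and it is unstable if $x,y$ also share $Q_{j+1}$.
\item If $x,y$ also share $Q_{j-1}$ and $w_j$ is not unstable, then $|w_j|\le e^{o(s_j)}(\chi_{k+1}(A_{j-1})+\eps_{j-1})|w_{j-1}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:affine},
\begin{equation}\label{eq:step}
|w_{j+1}-A_jP_jw_j|\le(\chi_{k+1}(A_j)+\eps_j)|w_j| .
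\end{equation}
If $w_j$ is unstable, then $|P_jw_j|\ge\alpha_j|w_j|/2$. So under either hypothesis of (i) we have $|A_jP_jw_j|\ge e^{-o(s_j)}\chi_k(A_j)|w_j|$, and (i) follows from \eqref{eq:gaps} and Lemma~\ref{lem:transversal}. For (ii), use $|w_j|\le4\alpha_j^{-1}\dist(w_j,U_{j-1})$ and \eqref{eq:step} with $j-1$ in place of $j$.
\end{proof}

The bound $\nu_j$ in (i) does not depend on the earlier steps, so the lemma can be iterated without accumulating errors in the angle.

\begin{proof}[Proof of Proposition~\ref{prop:key}(iii)]
Choose $m$ with $t_m>n$ and $\sqrt d\,r_m\le e^{-\lambda n}$, and let $1\le j\le m$. If $w_j$ is unstable, then $|w_j|\le|w_m|\le e^{-\lambda n}$ by Lemma~\ref{lem:cone}(i). Otherwise Lemma~\ref{lem:cone}(ii) gives $|w_j|\le e^{-\lambda n_{j-1}+o(s_j)}|w_{j-1}|$, since $\lambda\le L$ and $\eps_{j-1}\le e^{-Ln_{j-1}}$. This last factor is less than one.

The $s_j$ grow geometrically, so the terms $o(s_i)$, $i\le j$, add up to $o(t_j)$ as $j\to\infty$. For the index with $t_j\le n<t_{j+1}$ we therefore have $|w_j|\le e^{-\lambda t_j+o(n)}$. Finally $\lambda n_j\le s_j/50$ and $s_j\le s_0+\kappa n$. By Proposition~\ref{prop:key}(ii), for large $n$,
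\[
\dd(T^nx,T^ny)\le\exp\big(-\lambda n+\lambda n_j+s_j/10+o(n)\big)\le e^{-(\lambda-\kappa)n}.\qedhere
\]
\end{proof}

\subsection{The Markov Weights}

\begin{lemma}\label{lem:packing}
Let $x\in G$, and let $\Sigma$ be either the plane $\Pi_{j-1}$ or the plane $T^{t_j}x+V_j$, where all objects refer to the itinerary of $x$. Then $\Psi_j$ maps $\Sigma$ bijectively onto $\Pi_j$, with Jacobian $\alpha_jJ_j$ in the first case and $J_j$ in the second. The preimage in $\Sigma$ of $\Pi_j\cap Q_{j+1}$ is contained in $Q_j$.
\end{lemma}

\begin{proof}
The Jacobians follow from the definitions. By Lemma~\ref{lem:transversal}, the inverse of $\Psi_j|_\Sigma$ has Lipschitz constant at most $e^{o(s_j)}/\chi_k(A_j)$.

Let $z=T^{t_j}x$. By \eqref{eq:flat} at the previous step, $\dist(z,\Sigma)\le\nu_jr_j$; in the second case this distance is zero. Using Lemma~\ref{lem:transversal} again, we find $y\in\Sigma$ with $P_j(y-z)=0$ and $|y-z|\le\nu_jr_j$. Then $\Psi_j(y)=\Psi_j(z)$, and this point lies in $\Pi_j\cap Q_{j+1}$ by \eqref{eq:flat} and \eqref{eq:margin}.

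The preimage of $\Pi_j\cap Q_{j+1}$ is therefore within $e^{o(s_j)}r_{j+1}/\chi_k(A_j)$ of $y$. By \eqref{eq:gaps} it is within $\nu_jr_j$ of $z$, and by \eqref{eq:margin} it lies in $Q_j$.
\end{proof}

For an admissible triple we define
\[
p_j(Q_{j-1},Q_j;Q_{j+1})=\frac{v_{j+1}}{\alpha_jJ_jv_j},
\]
and we set $p_j=0$ for all other triples. Fix $(Q_{j-1},Q_j)$. The slices $\Pi_j\cap Q_{j+1}$ are disjoint as $Q_{j+1}$ varies. By Lemma~\ref{lem:packing}, for admissible triples their preimages in $\Pi_{j-1}$ have measure $v_{j+1}/(\alpha_jJ_j)$ and lie in $\Pi_{j-1}\cap Q_j$. Hence
\begin{equation}\label{eq:substoch}
\sum_{Q_{j+1}}p_j(Q_{j-1},Q_j;Q_{j+1})\le1 .
\end{equation}

Fix $\ell<m$. If $Q_\ell$ meets $T^{t_\ell}G$, let
\[
q_0(Q_\ell,Q_{\ell+1})=|\{y\in Q_\ell:\Psi_\ell(y)\in Q_{\ell+1}\}|,\qquad\text{so that}\quad\sum_{Q_{\ell+1}}q_0(Q_\ell,Q_{\ell+1})=|Q_\ell| .
\]
The weight of an admissible string $I=(Q_\ell,\dots,Q_m)$ is
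\begin{equation}\label{eq:weight}
q(I)=q_0\prod_{j=\ell+1}^{m-1}p_j=\frac{q_0\,v_m}{v_{\ell+1}\prod_{j=\ell+1}^{m-1}\alpha_jJ_j}.
\end{equation}
By \eqref{eq:substoch}, $\sum_Iq(I)\le1$.

\subsection{The Volume Estimate}
Let $Z_I$ be the set of points of $G$ with itinerary $I$, and let $\pr$ be the orthogonal projection onto $\Pi_{m-1}$. By \eqref{eq:flat} and \eqref{eq:margin}, $\pr(T^{t_m}Z_I)$ is contained in $\Pi_{m-1}\cap Q_m$.

\begin{lemma}\label{lem:volume}
There is $\eta$, independent of $\ell,m,I$ and tending to zero as $s_0\to\infty$, such that for every Borel set $B\subseteq\Pi_{m-1}$
\[
|\{x\in Z_I:\pr(T^{t_m}x)\in B\}|\le(1+\eta)\,q(I)\,\frac{\Haus^k(B)}{v_m}.
\]
In particular, $|Z_I|\le(1+\eta)q(I)$.
\end{lemma}

\begin{proof}
Let $Z$ be the set on the left, and let $\Sigma$ be a translate of $V_\ell$ that meets $T^{t_\ell}Z$. Put
\[
\Gamma_\ell=\Sigma\cap T^{t_\ell}Z,\qquad\Gamma_j=T^{t_j-t_\ell}\Gamma_\ell .
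\]
By Lemma~\ref{lem:cone}(i) and induction, for $j>\ell$ every chord of $\Gamma_j$ makes a negligible angle with $U_{j-1}$.

\medskip\noindent
\textbf{Claim:} for $\ell\le j<m$, and with $\alpha_\ell$ replaced by $1$,
\[
\alpha_jJ_j\,\Haus^k(\Gamma_j)\le(1+\nu_j)\,\Haus^k(\Gamma_{j+1}).
\]

For $j>\ell$, let $\varpi$ be the projection onto $U_{j-1}$ along $V_j^\perp$. Its norm is at most $1/\alpha_j$, which is tame. So it changes the lengths of the chords of $\Gamma_j$ by a factor $1\pm\nu_j$, and $\Haus^k(\Gamma_j)\le(1+\nu_j)\Haus^k(\varpi\Gamma_j)$. We have $A_jP_j\varpi=A_jP_j$, and $A_jP_j$ has Jacobian $\alpha_jJ_j$ on $U_{j-1}$. Therefore
\[
\alpha_jJ_j\,\Haus^k(\Gamma_j)\le(1+\nu_j)\,\Haus^k(A_jP_j\Gamma_j).
\]
For $j=\ell$ this holds because $\Gamma_\ell$ lies in a translate of $V_\ell$. By Lemma~\ref{lem:cone}(i), the map $T^{n_j}y\mapsto A_jP_jy$ from $\Gamma_{j+1}$ onto $A_jP_j\Gamma_j$ is $(1+\nu_j)$-Lipschitz. This proves the claim.

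\medskip
The restriction of $\pr$ to $\Gamma_m$ has a $(1+\nu_m)$-Lipschitz inverse, so $\Haus^k(\Gamma_m)\le(1+\nu_m)\Haus^k(B)$. Multiplying these inequalities, we obtain
\[
\Haus^k(\Sigma\cap T^{t_\ell}Z)\le(1+\eta)\,\frac{\Haus^k(B)}{J_\ell\prod_{j=\ell+1}^{m-1}\alpha_jJ_j}.
\]
By Lemma~\ref{lem:packing}, the same plane $\Sigma$ meets the set that defines $q_0$ in a set of measure exactly $v_{\ell+1}/J_\ell$. Integrating over the translates of $V_\ell$ gives
\[
|Z|=|T^{t_\ell}Z|\le(1+\eta)\,\frac{q_0\,\Haus^k(B)}{v_{\ell+1}\prod_{j=\ell+1}^{m-1}\alpha_jJ_j}.
\]
By \eqref{eq:weight}, this is the desired bound. The last assertion is the case $B=\Pi_{m-1}\cap Q_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}(i)]
Call a cube of $\D(s_\ell)$ \emph{dense} if $T^{t_\ell}\Lambda$ occupies at least a fraction $1-\delta/10$ of it. The sets $T^t\Lambda$ are finite in number, and $s_\ell\ge s_0/2$. By the Lebesgue density theorem, for large $s_0$ the cube $Q_\ell(x)$ is dense outside a set of $\mu$-measure $\delta/10$. The dense cubes have total volume at most $|\Lambda|/(1-\delta/10)$.

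Let $\mathbb Q$ be the law of the following Markov chain on pairs of cubes. The initial law is proportional to $q_0$, restricted to dense cubes $Q_\ell$. The transitions are the $p_j$, increased in any way to probability vectors, which is possible by \eqref{eq:substoch}. By Lemma~\ref{lem:volume}, every admissible $I$ that starts in a dense cube satisfies
\[
\mu(Z_I)\le\frac{1+\eta}{1-\delta/10}\,\mathbb Q(I).
\]
The sum of $\mu(Z_I)$ over these strings is at least $1-3\delta/10$. If $\mathbb P$ is the true law of the itinerary, then $\mathbb P(I)\ge\mu(Z_I)$. Hence, for large $s_0$,
\[
\sum_I\min\{\mathbb P(I),\mathbb Q(I)\}\ge\frac{(1-3\delta/10)(1-\delta/10)}{1+\eta}\ge1-\delta .
\]
This says that $\mathbb P$ and $\mathbb Q$ are within $\delta$ in total variation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plaques}}
The set in the statement is, up to a null set, a countable union of sets $G$ obtained from case (C), with varying $L,\kappa,\delta$. Properties (i)--(iii) of the theorem pass to subsets. So it suffices to partition one such $G$, which we do according to the past itinerary $(Q_j)_{j\le0}$.

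Property (ii) follows from Proposition~\ref{prop:key}(ii), since $s_j\ge\kappa|t_j|$.

To prove (i), let $x\neq y$ have the same past itinerary, and suppose that $w_0$ is not unstable. By Lemma~\ref{lem:cone}(i), no $w_j$ with $j\le0$ is unstable. Then Lemma~\ref{lem:cone}(ii) and \eqref{eq:gaps} give $|w_j|/r_j\le\nu_j|w_{j-1}|/r_{j-1}$ for all $j\le0$. Since $|w_j|/r_j\le\sqrt d$, this forces $w_0=0$, a contradiction. So $\dist(x-y,U_{-1})\le|x-y|/4$, and each element of the partition lies in a Lipschitz graph over $\Pi_{-1}$.

To prove (iii), take $m=0$ and assume $\eta\le1$. Consider Lebesgue measure on $G$, conditioned on $I=(Q_\ell,\dots,Q_0)$. By Lemma~\ref{lem:volume}, the conditional law of $\pr(x)$ is at most $D_\ell\,\Haus^k/v_0$, where $D_\ell=2q(I)/|Z_I|$. We have $\int_GD_\ell\le2$, so $\liminf_{\ell\to-\infty}D_\ell<\infty$ almost everywhere by Fatou's lemma.

By martingale convergence, these conditional laws converge weakly, almost everywhere, to the conditional law of $\pr(x)$ given the whole past itinerary. The limit therefore has a bounded density with respect to $\Haus^k$. By (i), $\pr$ is bi-Lipschitz on each element of the partition, and (iii) follows. \qed

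\end{document}
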